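\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\pr}{\mathbb P}
\newcommand{\ex}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\Out}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\Po}{\operatorname{Po}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bm}{\mathbf m}

\title{Spanning trees in the random hypergraph process:\\ universality and unions of perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $r\ge3$ and $\Delta$. We prove that, with probability tending to one, the random $r$-uniform hypergraph process contains all spanning hypertrees of maximum degree at most $\Delta$ at the moment when its last isolated vertex disappears. This establishes the hypergraph analogue of Montgomery's theorem on spanning trees in random graphs, in hitting time form. The proof passes from the process to the trees through a union of independent random perfect matchings.
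\end{abstract}

\section{Introduction}

The random $r$-uniform hypergraph process $H_0\subset H_1\subset\cdots$ starts from the empty hypergraph on $[n]$ and adds the $r$-subsets of $[n]$ one by one in a uniformly random order. Let $\tau$ be the first time at which no vertex is isolated. In the binomial model $H(n,p)$, this time corresponds to the edge probability $p_0=\log n/\binom{n-1}{r-1}$. Throughout the paper $r\ge3$ is fixed, an $r$-graph is an $r$-uniform hypergraph, and a.a.s.\ means with probability tending to one as $n\to\infty$.

No $r$-graph on $n$ vertices without isolated vertices can appear before time $\tau$, and it is natural to ask which ones appear exactly then. For perfect matchings this is Shamir's problem. Johansson, Kahn and Vu~\cite{JKV} found the order of the threshold, and Kahn~\cite{K1,K2} found the constant and the hitting time.

\begin{prop}[\cite{K2}]\label{p:Kahn}
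If $r\mid n$, then a.a.s.\ $H_\tau$ has a perfect matching.
\end{prop}

For loose Hamilton cycles, Frieze and P\'erez-Gim\'enez~\cite{FP,FP2} proved that the sharp threshold is $p_0$, and Le\'on and Liu~\cite{LL} recently obtained the hitting time.

Our subject is spanning trees. The \emph{incidence graph} $I(F)$ of an $r$-graph $F$ is the bipartite graph joining each edge of $F$ to its $r$ vertices. We call $F$ a \emph{hyperforest} if $I(F)$ is a forest, and a \emph{hypertree} if $I(F)$ is a tree. For graphs, Kahn conjectured that any given spanning tree of bounded degree appears at edge probability $O(\log n/n)$. Montgomery proved this in a stronger, universal form; see~\cite{CLZ} for recent developments.

\begin{prop}[\cite{M}]\label{p:Mont}
For every $\Delta$ there is $C$ such that a.a.s.\ $G(n,C\log n/n)$ contains every tree on $n$ vertices with maximum degree at most $\Delta$.
\end{prop}

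For $r\ge3$, the spread theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP} gives any one prescribed spanning hypertree of bounded degree in $H(n,Cp_0)$, for a large constant $C$. A union bound cannot turn this into universality: there are exponentially many hypertrees, whereas isolated vertices occur with polynomially small probability. To our knowledge, the analogue of Proposition~\ref{p:Mont} for $r\ge 3$ has remained open, and so has the sharp threshold for a general single hypertree. We settle both questions.

Our result also allows cycles, provided that they are long and few. For a graph $J$ with $e(J)$ edges, let $\cyc(J)$ be the number of edges outside a maximal forest of $J$. An $r$-graph $F$ on $n$ vertices is \emph{$K$-sparse} if $\cyc(J)\le Ke(J)/\log n$ for every subgraph $J$ of $I(F)$.

\begin{theorem}\label{thm:main}
Fix $r\ge3$, $\Delta\ge1$ and $K\ge0$.
\begin{enumerate}[(a)]
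\item A.a.s.\ $H_\tau$ contains every $r$-uniform hyperforest on $n$ vertices with all degrees between $1$ and $\Delta$.
\item For any $m=m(n)$, a.a.s.\ $H_\tau$ contains every $K$-sparse $r$-graph with $n$ vertices, $m$ edges and all degrees between $1$ and $\Delta$.
\end{enumerate}
\end{theorem}

In particular, $p_0$ is the sharp threshold for containing all spanning hypertrees of maximum degree at most $\Delta$, whenever such hypertrees exist. For fixed $c>0$, part (b) covers simultaneously all spanning disjoint unions of loose cycles with at least $c\log n$ edges each. Perfect matchings and loose Hamilton cycles are special cases. We do not obtain an independent proof of Proposition~\ref{p:Kahn}, however, because we use a result of~\cite{FP} that rests on Kahn's method.

Our strategy comes from the work of Gao, Isaev and P\'erez-Gim\'enez~\cite{GIP} on the Kim--Vu sandwich conjecture; see also~\cite{FP}. They place a union of independent perfect matchings between a sparse target and the binomial random graph. On one side, the matchings are extracted from a $k$-out model. On the other, the law of the target is compared with that of the matchings, and sufficiently many matchings turn this comparison into containment. Their target is a random regular graph and their comparison is contiguity. We need a comparison that holds for exponentially many targets at once. The intermediate results are described next.

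\subsection{Universality of unions of perfect matchings}

Let $N$ be divisible by $r$, let $X\subseteq[N]$ with $|X|\le\sqrt N$, and let $\bm=(m_1,\dots,m_q)$ be nonnegative integers with $rm_t\le N/4$. The set $X$ will represent the vertices of low degree in $H_\tau$. An \emph{$(X,\bm)$-template} is an $r$-graph $F$ on $[N]$ together with a partition of its edges into matchings $F_1,\dots,F_q$, called \emph{classes}, such that $|F_t|=m_t$ and
\begin{equation}\label{eq:template}
\cyc(J)+\max\{|V(J)\cap X|-1,\,0\}\le \frac{q\,e(J)}{\log N}
\quad\text{for every connected } J\subseteq I(F).
\end{equation}

\begin{theorem}\label{thm:matchings}
There is $C=C(r,q)$ such that the following holds for all large $N$, all $X$ and $\bm$ as above, and all $D\ge1$. Let $M_{t,a}$, for $t\in[q]$ and $a\in[D]$, be independent uniformly random perfect matchings of the complete $r$-graph on $[N]$. With probability at least $1-CD^{-1/(2r)}$, for every $(X,\bm)$-template $F$ there is a permutation $\varphi$ of $[N]$ such that
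\[
\varphi(X)=X,\qquad \varphi(F_t)\subseteq M_{t,1}\cup\dots\cup M_{t,D}\quad\text{for all }t\in[q].
\]
\end{theorem}

\subsection{Planting a template}\label{s:plant}

Split $[N]$ into $N/r$ fixed \emph{blocks} of size $r$. The preimages of the blocks under a uniformly random permutation form a uniformly random perfect matching. We therefore generate the matchings from a uniform element $\pi=(\pi_i)_{i\in\I}$ of $S_N^{\I}$, where $\I=[q]\times[D]$ is the set of \emph{colours}. Given a template $F$, define another probability measure $\nu_F$ on $S_N^\I$ in three steps.
\begin{enumerate}[(P1)]
\item Choose a uniformly random permutation $\varphi$ of $[N]$ with $\varphi(X)=X$.
\item Independently give each edge of class $t$ a colour $(t,a)$, with $a$ uniform in $[D]$.
\item Independently for each colour $i$, choose $\pi_i$ uniformly among the permutations that map $\varphi(f)$ onto a block for every edge $f$ of colour $i$.
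\end{enumerate}
Let $L_F$ be the density of $\nu_F$ with respect to the uniform measure. If $L_F(\pi)>0$, then the matchings given by $\pi$ contain $F$ in the sense of Theorem~\ref{thm:matchings}.

We use the orthogonal decomposition $L_F=1+\sum_{j\ge1}L_F^{=j}$ by polynomial degree, defined in Section~\ref{s:tools}. Decompositions of this kind are standard for subgraph counts~\cite{J} and for planted models~\cite{KWB}. The next two estimates are the core of the paper. In both, $C$ depends only on $r$ and $q$, and $N$ is large.

\begin{theorem}\label{thm:level}
For every $(X,\bm)$-template $F$ and every $j\ge1$, we have $\|L_F^{=j}\|_2^2\le C^jD^{-j/r}$.
\end{theorem}

\begin{theorem}\label{thm:dim}
For every $j\ge1$, the functions $L_F^{=j}$, where $F$ ranges over all $(X,\bm)$-templates, span a space of dimension at most $C^j$.
\end{theorem}

Universality costs only the square root of the dimension in each degree, and a large $D$ pays for this.

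\subsection{Embedding independent matchings into $H_\tau$}

The vertices of low degree in $H_\tau$ cannot lie in many edge-disjoint matchings, so we cover them separately. Given pairwise disjoint $r$-sets $e_x=\{x,y_{x,1},\dots,y_{x,r-1}\}$ for $x\in X$, put
\begin{equation}\label{eq:Vl}
V_\ell=\Bigl([n]\setminus\bigcup_{x\in X}e_x\Bigr)\cup\{y_{x,\ell}:x\in X\},\qquad \ell\in[r-1].
\end{equation}
Each $V_\ell$ has $n-(r-1)|X|$ elements.

\begin{theorem}\label{thm:coupling}
Fix $d\ge1$ and $\ell_1,\dots,\ell_d\in[r-1]$. The process can be coupled with a set $X\subseteq[n]$, disjoint labelled $r$-sets $(e_x)_{x\in X}$ as above, and matchings $M_1,\dots,M_d$ so that:
\begin{enumerate}[(a)]
\item $|X|\le n^{1/4}$ and $r$ divides $n-(r-1)|X|$;
\item given $X$ and $(e_x)$, the $M_i$ are independent, and $M_i$ is a uniform perfect matching of $V_{\ell_i}$;
\item a.a.s.\ $H_\tau$ contains all the edges $e_x$ and all the matchings $M_i$.
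\end{enumerate}
\end{theorem}

\section{Tools}\label{s:tools}

Norms of functions on $S_N$ and $S_N^\I$ are taken with respect to the uniform probability measure. We write $(a)_b$ for the falling factorial, and recall that $(a)_b\ge(a/e)^b$ for integers $0\le b\le a$.

Let $U_{\le j}$ be the space of functions on $S_N$ spanned by the indicators of events that prescribe at most $j$ values of the permutation. Let $U_j$ be the orthogonal complement of $U_{\le j-1}$ in $U_{\le j}$, with $U_0$ the constants. For a function $L$ on $S_N^\I$, let $L^{=j}$ be its orthogonal projection onto the sum of the spaces $\bigotimes_iU_{j_i}$ with $\sum_ij_i=j$.

We use three standard facts; see~\cite{DS,EFP,S}. Let $\rho^\lambda$ be the irreducible orthogonal representation indexed by a partition $\lambda$ of $N$, and let $f^\lambda$ be its dimension. Let $\bar\lambda$ be $\lambda$ with its first row removed, and let $T_j$ be the set of $j$-tuples of distinct elements of $[N]$.
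\begin{enumerate}[(R1)]
\item $U_j$ is spanned by the matrix entries of the $\rho^\lambda$ with $\lambda_1=N-j$.
\item If $\lambda_1=N-j$, then $\rho^\lambda$ occurs $f^{\bar\lambda}$ times in $\mathbb R^{T_j}$ and does not occur in $\mathbb R^{T_{j-1}}$ (Young's rule).
\item If $\lambda_1=N-j$, then $f^\lambda\le\binom Nj f^{\bar\lambda}$.
\end{enumerate}

Our first lemma bounds $\|L^{=j}\|_2$ by alternating sums of probabilities. Let $\nu$ be a probability measure on $S_N^\I$. For $c\in\I^j$ and $v,z\in[N]^j$, put
\[
\mu_c(v,z)=\nu\bigl(\pi_{c_s}(v_s)=z_s\text{ for all }s\in[j]\bigr).
\]
An \emph{array} is a family $\bu=(u_s^b)$ of elements of $[N]$, indexed by the \emph{positions} $(s,b)\in[j]\times\{0,1\}$. It is \emph{$c$-admissible} if the $2j$ pairs $(c_s,u_s^b)$ are distinct. For $b\in\{0,1\}^j$, write $\bu[b]=(u_1^{b_1},\dots,u_j^{b_j})$ and $|b|=\sum_sb_s$. Define
\[
\nabla_c(\bu,\bw)=\sum_{b,b'\in\{0,1\}^j}(-1)^{|b|+|b'|}\mu_c(\bu[b],\bw[b']).
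\]
Call $c$ \emph{balanced} if no colour occurs in it more than $N/4$ times.

\begin{lemma}\label{lem:diff}
Suppose that the density $L$ of $\nu$ lies in $\bigotimes_{i\in\I}U_{\le\lfloor N/4\rfloor}$. Then, for $j\ge1$,
\[
\|L^{=j}\|_2^2\le\frac{4^j}{j!\,N^j}\sum_{c}\sum_{\bu,\bw}\nabla_c(\bu,\bw)^2,
\]
where $c\in\I^j$ is balanced and $\bu,\bw$ are $c$-admissible.
\end{lemma}

\begin{proof}
For $k\le N/4$, let $\mathcal H_k\subseteq\mathbb R^{T_k}$ consist of the functions whose sum over any one coordinate is zero. Its orthogonal complement is spanned by the functions that ignore some coordinate. Let $P_k$ be the orthogonal projection onto $\mathcal H_k$. By (R2), all copies of $\rho^\lambda$ with $\lambda_1=N-k$ lie in $\mathcal H_k$.

Define an operator $R_k$ on $\mathbb R^{T_k}$ as follows. Given $u^0\in T_k$, choose $u^1\in T_k$ uniformly among the tuples disjoint from $u^0$, let $\bu=(u^0,u^1)$, and put
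\[
(R_kh)(u^0)=\ex\sum_{b\in\{0,1\}^k}(-1)^{|b|}h(\bu[b]).
\]
This operator kills every function that ignores a coordinate.

Now let $h\in\mathcal H_k$ and $A\subseteq[k]$, and put $Y=\{u^0_s:s\in A\}$. Sum $h(v)\prod_{s\in A}(1-\mathbf 1[v_s\in Y])$ over the $v\in T_k$ that agree with $u^0$ outside $A$. When the product is expanded, each term of degree less than $|A|$ ignores a coordinate in $A$, and so contributes zero. The sum therefore equals $(-1)^{|A|}\sum_{\sigma\in\operatorname{Sym}(A)}h(u^0\circ\sigma)$. It follows that
\[
(R_kh)(u^0)=\sum_{A\subseteq[k]}\frac1{(N-k)_{|A|}}\sum_{\sigma\in\operatorname{Sym}(A)}h(u^0\circ\sigma).
\]
Each inner sum is a positive multiple of an orthogonal projection preserving $\mathcal H_k$, and $A=\emptyset$ gives the identity. Thus $R_k$ is symmetric, vanishes on $\mathcal H_k^\perp$, and has all its eigenvalues on $\mathcal H_k$ at least one.

Fix $(j_i)_{i\in\I}$ with sum $j$ and all $j_i\le N/4$, and fix $c$ in which each colour $i$ occurs $j_i$ times. Regard $\mu_c$ as a matrix indexed by $\prod_iT_{j_i}$. Up to transposition, it is the $\nu$-average of the permutation representation on this set. Put $P=\bigotimes_iP_{j_i}$ and $R=\bigotimes_iR_{j_i}$. By Plancherel's formula and (R1)--(R3), the projection of $L$ onto $\bigotimes_iU_{j_i}$ has squared norm
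\[
\sum_{(\lambda^i):\,\lambda^i_1=N-j_i}\ \prod_if^{\lambda^i}\,\Bigl\|\ex_\nu\bigotimes_i\rho^{\lambda^i}(\pi_i)\Bigr\|_{\rm HS}^2
\le\prod_i\binom N{j_i}\|P\mu_cP\|_{\rm HS}^2
\le\frac{N^j}{\prod_ij_i!}\|R\mu_cR\|_{\rm HS}^2 .
\]
Each entry of $R\mu_cR$ is an average of $\nabla_c(\bu,\bw)$ over $\prod_i(N-j_i)_{j_i}^2\ge(N/2)^{2j}$ choices of $(u^1,w^1)$. By Jensen's inequality,
\[
\|R\mu_cR\|_{\rm HS}^2\le(2/N)^{2j}\sum_{\bu,\bw}\nabla_c(\bu,\bw)^2.
\]
There are $j!/\prod_ij_i!$ choices of $c$ for each $(j_i)$. Averaging over them and summing over $(j_i)$ proves the lemma.
\end{proof}

The next observation replaces a union bound.

\begin{lemma}\label{lem:max}
Let $\mathcal L$ be a finite family of functions on a finite probability space, spanning a space of dimension $k$. Then $\ex\max_{g\in\mathcal L}|g|\le\sqrt k\,\max_{g\in\mathcal L}\|g\|_2$.
\end{lemma}

\begin{proof}
Let $h_1,\dots,h_k$ be an orthonormal basis of the span. Every $g\in\mathcal L$ satisfies $|g|\le\|g\|_2(\sum_ih_i^2)^{1/2}$ pointwise, and $\ex\sum_ih_i^2=k$.
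\end{proof}

In the $k$-out $r$-graph $\Out(V,k)$, every vertex of $V$ chooses $k$ uniformly random $r$-subsets of $V$ containing it, all choices being independent. The following result is proved in~\cite[Section~3]{FP} by adapting the argument of~\cite{K1}.

\begin{prop}[\cite{FP}]\label{p:FP}
Fix $r\ge3$ and $\eps>0$, and let $r\mid n$. A.a.s.\ the union of $\Out([n],\lceil\eps^2\log n\rceil)$ and an independent uniformly random $r$-graph with $\lceil\eps n\log n\rceil$ edges has a perfect matching.
\end{prop}

\begin{corollary}\label{cor:out}
If $\delta>0$ is fixed and $r\mid n$, then a.a.s.\ $\Out([n],\lfloor\delta\log n\rfloor)$ has a perfect matching.
\end{corollary}

\begin{proof}
Generate $\lceil\eps n\log n\rceil$ independent uniform edges, each by choosing first a vertex and then an $r$-set containing it. A.a.s.\ these edges are distinct. If $\eps$ is small in terms of $\delta$, then a given vertex is chosen first at least $(\delta/2)\log n$ times with probability at most $(3e\eps/\delta)^{(\delta/2)\log n}=o(1/n)$. Hence both $r$-graphs in Proposition~\ref{p:FP} can a.a.s.\ be embedded in $\Out([n],\lfloor\delta\log n\rfloor)$.
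\end{proof}

\section{Proof of Theorem~\ref{thm:level}}

In this section and the next, $C$ denotes a constant that depends only on $r$ and $q$ and may change from line to line. Fix a template $F$ and take $\nu=\nu_F$.

Let $\omega$ be the outcome of (P1) and (P2), and let $Q_i$ be the union of the sets $\varphi(f)$ over the edges $f$ of colour $i$. Then $|Q_i|\le N/4$ and $\sum_i|Q_i|\le qN/4$. Given $\omega$, the density of $\pi_i$ depends only on its restriction to $Q_i$. So Lemma~\ref{lem:diff} applies, and $L_F^{=j}=0$ for $j>qN/4$. We assume from now on that $1\le j\le qN$.

\subsection{Cancellation from symmetry}

Call an array $\bu$ \emph{tied} if, for every $s$, at least one of $u_s^0,u_s^1$ lies in $X$ or equals another entry of $\bu$.

Given $c$ and an array $\bw$, partition the positions into \emph{cells}: $(s,b)$ and $(s',b')$ share a cell when $c_s=c_{s'}$ and the entries $w_s^b,w_{s'}^{b'}$ lie in the same block. Denote this partition by $\beta(c,\bw)$. Call a partition $\beta$ of the positions \emph{tied} if there is no $s$ for which both $(s,0)$ and $(s,1)$ are singletons. We write $|\beta|$ for its number of parts.

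\begin{lemma}\label{lem:vanish}
Let $\bu,\bw$ be $c$-admissible. Then $\nabla_c(\bu,\bw)=0$ unless both $\bu$ and $\beta(c,\bw)$ are tied.
\end{lemma}

\begin{proof}
Suppose that $\bu$ fails the condition at $s$. The transposition of $u_s^0$ and $u_s^1$ fixes $X$ and all other entries of $\bu$. By (P1), precomposing all the $\pi_i$ with it preserves $\nu_F$. It also changes the sign of $\nabla_c(\bu,\bw)$, which must therefore be zero.

Suppose that $\beta(c,\bw)$ fails the condition at $s$. Then $w_s^0$ and $w_s^1$ lie in different blocks, and these blocks contain no other entry of colour $c_s$. So some permutation mapping blocks to blocks exchanges these two entries and fixes the other entries of that colour. Postcomposing $\pi_{c_s}$ with it preserves $\nu_F$, by (P3), and again changes the sign.
\end{proof}

\begin{lemma}\label{lem:count}
The number of tied arrays and the sum $\sum_{\beta\text{ tied}}N^{|\beta|}$ are both at most $C^jN^{3j/2}j^{j/2}$.
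\end{lemma}

\begin{proof}
A set of size $h\le2j$ has at most $\binom hkk^{h-k}\le4^j(2j)^{h-k}$ partitions into $k$ parts. Consider a tied array with exactly $z$ entries in $X$. At most $j$ of its other $2j-z$ entries are unrepeated, so those entries take $k\le(3j-z)/2$ distinct values. For given $z$ and $k$, the number of such arrays is at most
\[
4^jN^{z/2}\cdot4^j(2j)^{2j-z-k}N^k
\le C^jN^{z/2}j^{2j-z}(N/j)^{(3j-z)/2}
\le C^jN^{3j/2}j^{j/2},
\]
where we used $|X|\le\sqrt N$ and $N/j\ge1/q$. Summing over $z$ and $k$ gives the first bound. The second is the same calculation with $z=0$.
\end{proof}

\subsection{Size of the remaining terms}

\begin{lemma}\label{lem:size}
Fix an array $\bu$ and a partition $\beta$ of the positions. Let $c$ range over the balanced sequences for which $\bu$ is $c$-admissible. There are numbers $A_c\ge0$ with
\[
\max_cA_c\le C^jN^{-j}D^{-j/r},\qquad\sum_cA_c\le C^jN^{-j},
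\]
such that $|\nabla_c(\bu,\bw)|\le A_c$ for every $c$-admissible $\bw$ with $\beta(c,\bw)=\beta$.
\end{lemma}

\begin{proof}
Let $E_c$ be the event, determined by $\omega$, that for every $s$ at least one of $u_s^0,u_s^1$ lies in $Q_{c_s}$. Suppose that $E_c$ fails at $s$. Precomposing $\pi_{c_s}$ with the transposition of $u_s^0$ and $u_s^1$ then preserves the law of $\pi$ given $\omega$. By admissibility, this transposition fixes the other entries of colour $c_s$. So this $\omega$ contributes zero to $\nabla_c(\bu,\bw)$, and
\begin{equation}\label{eq:restrict}
|\nabla_c(\bu,\bw)|\le\sum_{b,b'}\ex\Bigl[\mathbf 1_{E_c}\,\pr\bigl(\pi_{c_s}(u_s^{b_s})=w_s^{b'_s}\text{ for all }s\bigm|\omega\bigr)\Bigr].
\end{equation}

The events $E_c$ satisfy
\begin{equation}\label{eq:Ec}
\pr(E_c\mid\varphi)\le2^jD^{-j/r},\qquad\sum_c\mathbf 1_{E_c}\le(2q)^j.
\end{equation}
For the first bound, choose for each $s$ an entry that is to lie in $Q_{c_s}$. Given $\varphi$, the class of $c_s$ determines the only edge that can cover this entry, and that edge must receive colour $c_s$. By admissibility an edge serves at most $r$ indices $s$. Hence at least $j/r$ edges have their colours prescribed. The second bound holds because each vertex lies in at most $q$ of the sets $Q_i$.

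We now bound the conditional probability in~\eqref{eq:restrict} by a function of $\varphi$ that does not depend on $c$ or $\bw$. Fix $b,b'$ and put $v=\bu[b]$. Restricting $\beta$ to the positions $(s,b'_s)$ gives a partition $\gamma$ of $[j]$ into cells. For a set $Z$ of cells of $\gamma$, let $J_Z$ be the bipartite graph that joins each cell in $Z$ to the vertex $v_s$, for every $s$ in that cell. Say that $\varphi$ \emph{realises} $Z$ if the map $v_s\mapsto\varphi^{-1}(v_s)$ extends to an embedding of $J_Z$ in $I(F)$.

Suppose that the conditional probability in~\eqref{eq:restrict} is nonzero. Each $\varphi(f)$ is mapped onto a whole block. So in each cell, either no $v_s$ lies in $Q_{c_s}$, or all of them lie in a single edge $\varphi(f)$ of that colour. Let $Z$ be the set of cells of the second kind. Distinct cells in $Z$ give distinct edges, so $\varphi$ realises $Z$.

The edges of one colour are sent to distinct uniformly random blocks, and there are at most $N/(4r)$ of them. Thus each cell in $Z$ contributes a factor of at most $2r/N$. Given the images of all the $Q_i$, each of the other $j-e(J_Z)$ indices contributes a factor of at most $2/N$, because $c$ is balanced and $|Q_i|\le N/4$. The conditional probability is therefore at most
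\[
G_{b,b'}(\varphi)=(2r/N)^{j}\sum_{Z\subseteq\gamma}N^{e(J_Z)-|Z|}\,\mathbf 1[\varphi\text{ realises }Z].
\]

We claim that $\ex G_{b,b'}\le C^jN^{-j}$. Consider a set $Z$ that some $\varphi$ realises. Suppose that $J_Z$ contains $h$ vertices of $[N]$, of which $k$ lie in $X$. Suppose also that it has $\kappa$ components, of which $\kappa_1$ meet $X$. Root each component at a vertex, in $X$ if possible. Since $I(F)$ has maximum degree at most $\max\{q,r\}$, there are at most $C^jN^{\kappa-\kappa_1}|X|^{\kappa_1}$ embeddings of $J_Z$ that respect membership of $X$. Each agrees with $\varphi^{-1}$ with probability
\[
\frac1{(N-|X|)_{h-k}\,(|X|)_k}\le C^jN^{-(h-k)}|X|^{-k},
\]
where powers $0^0$ are read as one. As $k\ge\kappa_1$ and $\cyc(J_Z)=e(J_Z)-|Z|-h+\kappa$, we obtain
\[
N^{e(J_Z)-|Z|}\,\pr(\varphi\text{ realises }Z)\le C^jN^{\cyc(J_Z)+k-\kappa_1}\le C^je^{qj}.
\]
The last step applies~\eqref{eq:template} to each component of the image of $J_Z$. There are at most $2^j$ sets $Z$, so the claim follows.

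Put $A_c=\sum_{b,b'}\ex[\mathbf 1_{E_c}G_{b,b'}]$. The lemma follows from~\eqref{eq:restrict}, \eqref{eq:Ec} and the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
For given $c$ and $\beta$, at most $r^{2j}N^{|\beta|}$ arrays $\bw$ satisfy $\beta(c,\bw)=\beta$. For given $\bu$ and $\beta$, Lemma~\ref{lem:size} gives
\[
\sum_cA_c^2\le\max_cA_c\cdot\sum_cA_c\le C^jN^{-2j}D^{-j/r}.
\]
By Lemmas~\ref{lem:diff}, \ref{lem:vanish} and~\ref{lem:count},
\[
\|L_F^{=j}\|_2^2\le\frac{C^j}{j!\,N^j}\bigl(N^{3j/2}j^{j/2}\bigr)^2N^{-2j}D^{-j/r}
=C^j\,\frac{j^j}{j!}\,D^{-j/r}.
\]
Since $j^j\le e^jj!$, this completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm:dim} and~\ref{thm:matchings}}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
The projection $L_F^{=j}$ is a linear function, independent of $F$, of the vector $\mu^F=(\mu_c(v,z))_{c,v,z}$ of probabilities under $\nu_F$, where $c\in\I^j$ and $v,z\in[N]^j$. It suffices to bound the dimension of the span of these vectors.

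For $Y\subseteq[N]$ with $|Y|\le j$, consider the subgraph of $I(F)$ induced by $Y$ and the edges of $F$ meeting $Y$. Label each edge of $F$ by its class, and each vertex by whether it lies in $X$. The isomorphism class of this labelled graph is the \emph{type} of $Y$. Let $n_F(\theta)$ be the number of sets of type $\theta$.

Fix $c,v,z$, and put $U=\{v_1,\dots,v_j\}$. Given $\omega$, the probability that $\pi_{c_s}(v_s)=z_s$ for all $s$ depends only on the following data:
\begin{enumerate}[(i)]
\item which $v_s$ lie in $Q_{c_s}$, and which of these are covered by the same edge of colour $c_s$;
\item the number of edges of each colour.
\end{enumerate}
The set $Y=\varphi^{-1}(U)$ is uniform among the sets with $|Y|=|U|$ and $|Y\cap X|=|U\cap X|$. Given $Y$, the restriction of $\varphi$ to $Y$ is a uniform bijection onto $U$ respecting $X$. The data in (i) are determined by this bijection and the colours of the edges meeting $Y$. The other edges are coloured independently, and their number in each class is determined by $\bm$ and the type of $Y$. So the joint law of (i) and (ii), given $Y$, depends only on the type of $Y$. Hence
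\[
\mu^F=\sum_\theta n_F(\theta)\,g_\theta
\]
for vectors $g_\theta$ that do not depend on $F$.

It remains to count the types that occur in templates. Such a type has at most $(q+1)\min\{j,N\}$ nodes and at most $qj$ edges. By~\eqref{eq:template}, it is a forest with at most $q^2j/\log N$ additional edges. There are at most $4^h$ unlabelled forests on $h$ nodes, and each has at most $(q+2)^h$ labellings. The additional edges can be chosen in at most $(CN^2)^{q^2j/\log N}\le C^j$ ways. So there are at most $C^j$ types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matchings}]
Let $\pi$ be uniform in $S_N^\I$. By Theorems~\ref{thm:level} and~\ref{thm:dim} and Lemma~\ref{lem:max},
\[
\ex\max_F|L_F(\pi)-1|\le\sum_{j\ge1}\ex\max_F|L_F^{=j}(\pi)|\le\sum_{j\ge1}\bigl(CD^{-1/(2r)}\bigr)^j .
\]
We may assume that $CD^{-1/(2r)}\le1/2$, since otherwise the theorem is trivial with constant $2C$. By Markov's inequality, with probability at least $1-2CD^{-1/(2r)}$ we have $L_F(\pi)>0$ for every template $F$. As noted in Section~\ref{s:plant}, this gives the required embeddings.
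\end{proof}

\section{Proof of Theorem~\ref{thm:coupling}}

We adapt the $k$-out coupling of~\cite{FP,GIP} to the hitting time. As in~\cite{DK,K2}, the vertices of low degree are covered first.

Let each $r$-set arrive according to an independent Poisson process of rate $1/\binom{n-1}{r-1}$. Give each arrival a \emph{tail}, chosen uniformly from its vertices, and call its other vertices \emph{heads}. The first arrivals of the $r$-sets generate the hypergraph process. The expected number of isolated vertices at time $t$ is $ne^{-t}$, and the usual moment calculation shows that a.a.s.\ the last one disappears between times $0.9\log n$ and $2\log n$.

Call an arrival \emph{early}, \emph{middle} or \emph{late} if its time divided by $\log n$ lies in $[0,0.05)$, $[0.05,0.1)$ or $[0.1,0.9)$, respectively. A.a.s.\ all these arrivals belong to $H_\tau$. The number of early arrivals with a given tail has distribution $\Po(\lambda)$, where $\lambda=0.05\log n/r$, and the same holds for middle arrivals. Let $k=\lfloor\delta\log n\rfloor$, where $\delta>0$ is small enough that
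\[
k\le\lambda/2,\qquad\pr\bigl(\Po(0.79\log n)\le k\bigr)\le n^{-0.78}.
\]

\subsection{Covering the vertices of low degree}

First expose the number of early arrivals with each tail. Let $B$ consist of $1,\dots,r$ and all vertices for which this number is at most $k$. A.a.s.\ $|B|\le n/\log n$.

A late arrival is \emph{private} to $v\in B$ if it meets $B$ exactly in $v$. Next expose the numbers of private arrivals. These are independent Poisson variables with mean $(0.8-o(1))\log n$. Let $X_0$ be the set of $v\in B$ with fewer than $k$ private arrivals. A.a.s.\ $|X_0|\le n^{1/4}-r$, the set $X_0$ avoids $[r]$, and all the exposed numbers are at most $10\log n$. Add fewer than $r$ elements of $[r]$ to $X_0$ to obtain $X\subseteq B$ with $r\mid n+|X|$. Then (a) holds.

Finally, expose all arrivals up to time $2\log n$ that meet $X$. We claim that a.a.s.
\begin{enumerate}[(i)]
\item no exposed arrival contains two vertices of $X$, and exposed arrivals containing different vertices of $X$ are disjoint;
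\item each $v\notin B$ is the tail of at most one early arrival meeting $X$.
\end{enumerate}
Indeed, before this last exposure the counted arrivals are independent and uniform in their respective ranges, and the remaining arrivals form an independent Poisson process. So the expected number of arrivals up to time $2\log n$ containing two given vertices is $O(\log n/n)$. The expected number of violations of (i) is therefore
\[
O\bigl(|X|^2(\log n/n+n(\log n/n)^2)\bigr)=o(1).
\]
The probability that (ii) fails is $O\bigl(n(|X|\log n/n)^2\bigr)=o(1)$.

A.a.s.\ each $x\in X$ lies in an exposed arrival. Let $e_x$ be the first one, with its other vertices labelled in increasing order. These edges belong to $H_\tau$, and they are disjoint by (i).

All the requirements in this subsection are determined by the exposed information. If one of them fails, choose $X$ and $(e_x)$ arbitrarily subject to (a), and choose the $M_i$ independently according to (b). Otherwise, condition on the exposed information and proceed as follows.

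\subsection{Extracting the matchings}

We first find $\Out(V',k)$, where $V'=[n]\setminus X$, among the early, middle and late arrivals. By (ii), a vertex $v\notin B$ is the tail of at least $k$ early arrivals inside $V'$. These are independent uniform $r$-subsets of $V'$ containing $v$, and we take $k$ of them.

Let $v\in B\setminus X$, and let $\theta=o(1)$ be the proportion of the $(r-1)$-subsets of $V'\setminus\{v\}$ that meet $B$. There are at least $k$ arrivals private to $v$, and they are independent and uniform among the $r$-sets meeting $B$ exactly in $v$. The middle arrivals inside $V'$ with tail $v$ and some head in $B$ are also independent and uniform in their range. Their number is Poisson with mean
\[
(1-o(1))\lambda\theta\ge-k\log(1-\theta),
\]
so it stochastically dominates $\Bin(k,\theta)$. We may therefore toss $k$ independent coins with success probability $\theta$, coupled to this number so that it is at least the number of successes. Use a new middle arrival of this kind for each success, and a new private arrival for each failure. The result is $k$ independent uniform $r$-subsets of $V'$ containing $v$. Different vertices use disjoint families of arrivals, so we have constructed $\Out(V',k)$.

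Divide the choices of each vertex into $d$ groups of size $\lfloor k/d\rfloor$, ignoring any remainder. Let $\Gamma_i$ consist of the choices in the $i$th groups that lie inside $V_{\ell_i}$. The $\Gamma_i$ are independent, and the law of $\Gamma_i$ is invariant under permutations of $V_{\ell_i}$. Let $M_i$ be a uniformly chosen perfect matching of $\Gamma_i$ if there is one, and a uniform perfect matching of $V_{\ell_i}$ otherwise. Then (b) holds by symmetry.

Since $|V'\setminus V_{\ell_i}|\le rn^{1/4}$, a.a.s.\ no vertex of $V_{\ell_i}$ loses more than one choice from its $i$th group. Given which choices are lost, the others are independent and uniform inside $V_{\ell_i}$. Thus $\Gamma_i$ a.a.s.\ contains $\Out(V_{\ell_i},\lfloor k/d\rfloor-1)$, which a.a.s.\ has a perfect matching by Corollary~\ref{cor:out}. This proves (c).\qed

\section{Proof of Theorem~\ref{thm:main}}

Part (a) follows from part (b). Indeed, a hyperforest with $m$ edges has $n-(r-1)m$ components, and each component with an edge has a vertex of degree one. While there are at least $r$ components, add an edge through vertices of degree one in $r$ of them. We end with a hyperforest with exactly $\lfloor(n-1)/(r-1)\rfloor$ edges and maximum degree at most $\max\{\Delta,2\}$. It is $0$-sparse.

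We now prove (b). Let $\mathcal F$ be the family of $r$-graphs in the statement, which we may assume is nonempty. For $F\in\mathcal F$ we have $n\le rm\le\Delta n$ and
\[
(r-1)m-n\le\cyc(I(F))\le Krm/\log n=o(n).
\]
Since $r\ge3$, it follows that $rm\le(3/2+o(1))n$. Put $\Lambda=r^2\Delta$, and fix an integer
\[
q\ge3r\Lambda+K(r+1)+6\log(\Delta+r).
\]
For $t\in[q]$, let $\ell(t)\in[r-1]$ be congruent to $t$ modulo $r-1$.

Fix $D$, and apply Theorem~\ref{thm:coupling} with $d=qD$ to obtain $X$, $(e_x)$ and perfect matchings $M_{t,a}$ of $V_{\ell(t)}$. Condition on $X$ and $(e_x)$. Put $N=n-(r-1)|X|$, and let $m_1,\dots,m_q$ be as equal as possible with sum $m-|X|$. Then $m_t=\Theta(n)$, $rm_t\le N/4$ and $|X|\le\sqrt N$ for large $n$. The vector $\bm$ is the same for all $F\in\mathcal F$.

\subsection{Reduction to templates}

We contract one edge of $F$ for each $x\in X$. Contracting an edge in this way is the device used by Ferber~\cite{F} to remove divisibility conditions.

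Let $F\in\mathcal F$. At least $2n-rm\ge n/3$ vertices have degree one, so at least $n/(3r)$ edges contain such a vertex. Put $h=\log n/(2\log(\Delta+r))$. Balls of radius $h$ in $I(F)$ have $O(\sqrt n)$ nodes. We can therefore greedily choose edges
\[
f_x=\{z_{x,0},z_{x,1},\dots,z_{x,r-1}\},\qquad x\in X,
\]
at pairwise distance greater than $h$ in $I(F)$, such that each $z_{x,0}$ has degree one.

Delete each $f_x$ and merge its vertices into one \emph{special} vertex. By sparsity, two edges of $F$ share at most one vertex when $n$ is large. So we obtain an $r$-graph $F^*$ with $N$ vertices, $m-|X|$ edges and maximum degree at most $r\Delta$. Its special vertices are at pairwise distance greater than $h-2$ in $I(F^*)$.

\begin{lemma}\label{lem:reduce}
With the special vertices playing the role of $X$, the $r$-graph $F^*$ satisfies~\eqref{eq:template}. Its edges can be partitioned into matchings of sizes $m_1,\dots,m_q$ so that every edge that contained a vertex $z_{x,\ell}$ with $\ell\ge1$ has a class $t$ with $\ell(t)=\ell$.
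\end{lemma}

\begin{proof}
Let $J\subseteq I(F^*)$ be connected, with at least one edge and with $k$ special vertices. Then $k\le e(J)$. Expanding each special vertex into the star of the corresponding $f_x$ gives a subgraph of $I(F)$ with the same value of $\cyc$ and at most $(r+1)e(J)$ edges. Hence $\cyc(J)\le K(r+1)e(J)/\log n$. If $k\ge2$, then $J$ contains $k$ disjoint paths of length $\lfloor(h-2)/2\rfloor\ge h/3$, one starting at each special vertex. So $k\le3e(J)/h$. By the choice of $q$, this proves~\eqref{eq:template}.

Each edge of $F^*$ meets at most $\Lambda$ others. Call an edge \emph{anchored} if it contains a special vertex. There are $o(n)$ anchored edges, and each contains only one special vertex. Each value of $\ell(t)$ is taken by more than $\Lambda$ classes. We can thus greedily give the anchored edges classes of the required kind, with intersecting edges in different classes. Extend this arbitrarily to a partition with sizes $m_1,\dots,m_q$.

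Suppose that two intersecting edges have the same class $t$. One of them, say $g$, is not anchored. Choose an edge $g'$ that is not anchored, meets no edge of class $t$, and whose class appears on no edge meeting $g$. These conditions exclude at most $2\Lambda\max_um_u+o(n)$ edges, so $g'$ exists. Exchanging the classes of $g$ and $g'$ preserves the sizes and decreases the number of intersecting pairs within classes. Repeating this step gives the required partition.
\end{proof}

\subsection{Completing the embedding}

Let $V^*=\bigl([n]\setminus\bigcup_xe_x\bigr)\cup X$, a set of size $N$. Identify each $V_\ell$ in~\eqref{eq:Vl} with $V^*$ by sending $y_{x,\ell}$ to $x$. The $M_{t,a}$ then become independent uniform perfect matchings of $V^*$. By Lemma~\ref{lem:reduce}, we may regard every $F^*$ as an $(X,\bm)$-template on $V^*$.

By Theorems~\ref{thm:matchings} and~\ref{thm:coupling}, with probability at least $1-CD^{-1/(2r)}-o(1)$ the conclusions of Theorem~\ref{thm:matchings} and Theorem~\ref{thm:coupling}(c) both hold. Suppose that they do. Let $F\in\mathcal F$, and let $\varphi$ be the resulting embedding of $F^*$.

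Map each vertex of $F$ outside the edges $f_x$ according to $\varphi$. If $\varphi$ sends the special vertex arising from $f_x$ to $x'\in X$, map $z_{x,0}$ to $x'$, and map $z_{x,\ell}$ to $y_{x',\ell}$ for $\ell\in[r-1]$. This is a bijection onto $[n]$, and it takes $f_x$ to $e_{x'}$. No other edge of $F$ contains $z_{x,0}$. By the condition on classes in Lemma~\ref{lem:reduce}, every other edge of $F$ is taken to an edge of some $M_{t,a}$, now viewed again as a matching of $V_{\ell(t)}$. Hence $H_\tau$ contains $F$.

We have shown that $H_\tau$ contains every member of $\mathcal F$ with probability at least $1-CD^{-1/(2r)}-o(1)$. The constant $C$ does not depend on $D$, and $D$ is arbitrary. This proves the theorem.\qed

\end{document}
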